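\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CT}{CT}
\newtheorem*{Theorem}{Theorem}
\newtheorem*{Lemma}{Lemma}
\newtheorem*{Corollary}{Corollary}
\newcommand{\ssec}{\subsection*}

\begin{document}

\title{Hilbert's theorems for invariants of the classical supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be one of the supergroups $GL(m|n)$, $GQ(n)$, $OSp(m|2n)$, $Pe(n)$, and let $V$ be any tensor module over $G$. The algebra $A$ of invariant polynomials on $V$ need not be Noetherian. We prove that all invariants are nevertheless obtained from $1$ by repeated application of finitely many invariant differential operators, that the Poincar\'e series of $A$ is rational, and that $\Spec A$ is a categorical quotient of $V$. We determine which points of $V$ have the same invariants. For the two superanalogs of the general linear group we prove explicit Molien--Weyl formulas; the one for $GQ(n)$ involves the arcsine.
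\end{abstract}

\maketitle

\section*{Introduction}

\ssec{Problem formulation}
The invariant theory of a classical group has two halves. Weyl's fundamental theorems tell how to write the invariants down. Hilbert's theorems tell that finitely many of them suffice, that their Poincar\'e series is rational, and which points they separate.

For the four series of classical supergroups the first half is known \cite{S1,S2,BR,LZ,DLZ}. The second breaks down at once, since the invariants of a single supermatrix are not finitely generated. For even supermatrices Berezin and Kac \cite{Be,Ka} found a substitute: finitely many supertraces generate the others rationally. Shander \cite{Sh} described the invariant functions of one queer matrix and of one odd matrix. He showed that even this substitute fails there, because the invariants of positive degree are nilpotent. He also stressed how little these invariants say about orbits, and had to look for the quotient outside the category of supermanifolds.

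This leaves three questions, which make sense for tensors of any type:

1) In what sense are the invariants finitely generated?

2) What do they remember about a tensor, and is there a quotient?

3) How many invariants are there in each degree?

We answer them for all four series and all \emph{tensor modules}. These are the direct summands of finite sums of the spaces $E^{\otimes a}\otimes E^{*\otimes b}$ and their parity shifts, where $E$ is the standard module. For an ordinary classical group every finite-dimensional module is of this kind. In the super case the class contains all tuples of supermatrices and of multilinear forms, and all finite-dimensional projective modules.

\ssec{Related results}
For supersymmetric polynomials and related algebras of Weyl groupoid invariants, which correspond to adjoint actions, Musson proved a Nullstellensatz and constructed the quotient \cite{Mu1,Mu2}. Our induction on the rank follows his. A numerical criterion for supergroup actions, under additional conditions on the action, is given in \cite{QRT}. Regts and Sevenster \cite{RS} conjectured a Nullstellensatz for orthosymplectic invariants in the language of graphs. Whistler \cite{Wh} recently proved their related conjecture on edge-connection rank by means of Deligne's theorem on tensor categories.

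Berele \cite{Ber} studied contour integrals that count invariants of several supermatrices. Budzik \cite{Bu} proposed an exact formula for $GL(m|n)$ acting on matrices, vectors and covectors; it has been proved for matrices, see \cite[\S5.2]{BG}.

The exact sequence in \S3 is essentially known from the study of tensor ideals and of the Duflo--Serganova functor, see Coulembier \cite{Co} and Hoyt--Reif \cite{HR}. We include a proof for all four series. The transfer ideal is borrowed from modular invariant theory. For reductive groups it is classical that the invariants form a simple module over the invariant differential operators, cf. \cite{Wa}.

\ssec{Our result}
Let $G$ be a classical supergroup, $V$ a tensor module, and $A=\C[V]^G$.

{\sl There are finitely many invariant differential operators $\theta_1,\dots,\theta_N$, each raising the degree, such that $A$ is spanned by the polynomials $\theta_{i_1}\cdots\theta_{i_k}(1)$} (Theorem 4.1). This is Hilbert's finiteness theorem, with differential operators in place of multiplications.

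{\sl Two points of $V$ have the same invariants if and only if they can be brought to one point by moves of two kinds}: degeneration within an orbit closure, and the shift $v\mapsto v+yw$, where $y$ is an odd element of the Lie superalgebra with semisimple square and $yv=y^2w=0$ (Theorem 4.2). In particular, this gives a Hilbert--Mumford criterion for the null cone. {\sl The morphism $V\to\Spec A$ is surjective and is a categorical quotient in the category of all superschemes} (Theorem 4.3).

{\sl The Poincar\'e series of $A$ is rational} (Theorem 5.4). For $GL(m|n)$, Budzik's formula holds for every tensor module (Theorem 5.2). For $GQ(n)$ there is a formula of a different shape (Theorem 5.3).

In \S1 we collect the facts that we quote. \S2 deals with an arbitrary representation of an arbitrary quasireductive supergroup, and \S3 passes from a classical supergroup to a smaller one. The main theorems are proved in \S\S4--5, and \S6 gives examples.

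\section*{\S1. Background}

\ssec{1.1}
The ground field is $\C$. Supergroups are affine algebraic; $G_0$ is the group underlying $G$, and $\g$ is its Lie superalgebra. Modules are rational, and $\Pi$ is the parity shift. The space $\Hom_G$ includes odd morphisms, while isomorphisms and direct decompositions are even. The dimension $\dim$ and the character $\ch$ ignore parity. Symmetric powers, exterior powers and Schur functors $S_\lambda$ obey the sign rule.

A finite-dimensional module $V$ is regarded as a superscheme, with algebra of functions $\C[V]=S(V^*)$ and set of closed points $V_{\bar0}$. We write $A=\C[V]^G=\bigoplus A_d$. Its elements are the $G(\Lambda)$-invariant polynomial functions on $(V\otimes\Lambda)_{\bar0}$ that are functorial in the supercommutative superalgebra $\Lambda$.

\ssec{1.2}
A supergroup is \emph{quasireductive} if $G_0$ is reductive, not necessarily connected. For such $G$ we use the following facts, see \cite{Se}, \cite[\S2]{SS}, \cite{MT}.

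Projective and injective modules coincide, and remain such after tensoring with any module. The injective hull of the trivial module is finite-dimensional. If $K\subset G$ is also quasireductive, then $G/K$ is smooth and affine, with underlying variety $G_0/K_0$; induction from $K$ preserves injectivity, and restriction to $K$ preserves projectivity.

\ssec{1.3}
An element $y\in\g_{\bar1}$ is \emph{homological} if $y^2=\frac12[y,y]$ is semisimple in the Lie algebra of the algebraic group $G_0$. The Duflo--Serganova functor
$$M_y=\Ker y/(\Ker y\cap yM)$$
is additive and symmetric monoidal, preserves superdimension, and kills projective modules if $y\ne0$ \cite{GHSS,SS}. We need two theorems.

(a) A quasireductive supergroup is \emph{linearly reductive}, i.e., all its modules are semisimple, if and only if it has no nonzero homological elements \cite[Theorem 1.2]{Sm}.

(b) Let $M$ be a finite-dimensional module over $GL(m|n)$ or $OSp(m|2n)$, or a simple module over $GQ(n)$. If $M_y=0$ for all homological $y\neq0$, then $M$ is projective. See \cite[Theorem 10.4]{GHSS}, \cite[Theorem 27]{SV} and \cite[Corollary 5.3.2]{GS}.

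All these properties depend only on the identity component.

\ssec{1.4}
A \emph{classical supergroup} $G=G(E)$ is the full automorphism supergroup of a finite-dimensional superspace $E$ with one of the following structures:
\begin{center}
\begin{tabular}{ll}
$GL(m|n)$: & no structure;\\
$GQ(n)$: & an odd involution $\sigma$;\\
$OSp(m|2n)$: & a nondegenerate even element $c\in S^2E$;\\
$Pe(n)$: & a nondegenerate odd element $c\in S^2E$.
\end{tabular}
\end{center}
In each series $E$ is determined, with its structure, by its even and odd dimensions. Set $E^{a,b}=E^{\otimes a}\otimes E^{*\otimes b}$. In the last two series $E^*$ is $E$ or $\Pi E$, so we may take $b=0$. Tensor modules are closed under duals, tensor products and symmetric powers. A finite-dimensional projective module is a tensor module, since it is a subquotient of one and is also injective.

The \emph{first fundamental theorem} \cite{S1,S2,BR,LZ,DLZ} states that the morphisms between the spaces $E^{a,b}$ are generated, under composition, tensor product and linear combination, by permutations of factors, evaluation, coevaluation, and the structure maps ($\sigma$, or $c$ and its inverse form).

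For $G\ne GQ(n)$ put $E_\lambda=S_\lambda E$. If $E=\C^{p|q}$, this module is nonzero exactly when $\lambda_{p+1}\le q$, and its $GL(p|q)$-character is the hook Schur function $s_\lambda(u/w)$ \cite{BR}.

For $G=GQ(n)$, let $\lambda$ be a strict partition with $\ell$ parts, and let $E_\lambda$ be the image in $E^{\otimes|\lambda|}$ of a corresponding primitive even idempotent of the Sergeev superalgebra. Its character is $2^{\lceil\ell/2\rceil}P_\lambda(u_1,\dots,u_n)$, where $P_\lambda$ is Schur's $P$-function. It is zero for $\ell>n$. Otherwise it is simple, and $\dim\End_G E_\lambda$ is $1$ for even $\ell$ and $2$ for odd $\ell$ \cite{S1}.

The \emph{Schur modules} are the $E_\lambda\otimes E_\mu^*$ in the first two series and the $E_\lambda$ in the last two. Every $E^{a,b}$ is a direct sum of Schur modules and their parity shifts.

\ssec{1.5}
\begin{Lemma}
The dimension of the space of invariants in a nonzero Schur module depends only on the series and the partitions. It is $\delta_{\lambda\mu}$ for $GL$ and $2^{2\lceil\ell/2\rceil-\ell}\delta_{\lambda\mu}$ for $GQ$. For $OSp$ it is $1$ if all rows of $\lambda$ are even, and for $Pe$ it is $1$ if $\lambda=(q_1+1,\dots,q_k+1|q_1,\dots,q_k)$ in Frobenius notation; otherwise it is $0$.
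\end{Lemma}

\begin{proof}
The first two cases are Schur's lemma. In the others there are no invariants unless $|\lambda|=2l$. Let $\Phi=S^l\circ S^2$ if $c$ is even and $\Phi=\Lambda^l\circ S^2$ if $c$ is odd, so that $c^{\otimes l}\in\Phi(E)$. By the first fundamental theorem, each invariant in $E_\lambda$ equals $\phi(c^{\otimes l})$ for a morphism of functors $\phi:\Phi\to S_\lambda$. A nonzero $\phi$ is a split surjection. The $GL(E)$-orbit of $c$ is open in the superspace $S^2E$, resp. $\Pi S^2E$, so $c^{\otimes l}$ generates the $GL(E)$-module $\Phi(E)$. Hence $\phi(c^{\otimes l})\ne0$ if $\phi\neq0$ and $E_\lambda\ne0$. The dimension is therefore the multiplicity of $S_\lambda$ in $\Phi$, which is given by Littlewood's identities \cite[I.5, Examples 5 and 9]{Ma}.
\end{proof}

\section*{\S2. The transfer ideal}

In this section $G$ is any quasireductive supergroup and $V$ is any finite-dimensional $G$-module.

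\ssec{2.1}
Let $I\supset\C\cdot1$ be the injective hull of the trivial module. For a module $M$ put
$$J(M)=\{\phi(1)\mid\phi\in\Hom_G(I,M)\}\subset M^G.$$
The \emph{transfer ideal} is the graded ideal $J=J(\C[V])$ of $A$. We shall use three properties.

(i) A surjection $M\to N$ maps $J(M)$ onto $J(N)$, because $I$ is projective.

(ii) If $M$ is injective, then $J(M)=M^G$.

(iii) If $\cO$ is a $G$-superalgebra and $1\in J(\cO)$, then every equivariant $\cO$-module $N$ is injective over $G$. Indeed, the identity of $N$ factors as $N\to I\otimes N\to\cO\otimes N\to N$.

\ssec{2.2}
Let $\cD$ be the superalgebra of differential operators on $V$ with polynomial coefficients. It is left and right Noetherian. An operator has \emph{degree} $j$ if it maps each $\C[V]_d$ to $\C[V]_{d+j}$. As a $G$-module,
$$\cD=\bigoplus_{a,b}S^bV^*\otimes S^aV,$$
and the summand with indices $a,b$ restricts isomorphically onto $\Hom(\C[V]_a,\C[V]_b)$. So every $G$-morphism $\C[V]_a\to\C[V]_b$ is the restriction of an element of $\cD^G$ of degree $b-a$. Below, ``homogeneous'' refers to both degree and parity.

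\begin{Lemma}
Suppose that $J\ne0$, and let $k$ be the least degree with $J_k\neq0$.

$1)$ There are homogeneous $\theta_1,\dots,\theta_N\in\cD^G$ of positive degree such that $J_d\subset\sum\theta_iJ$ for all $d>k$.

$2)$ There is a finite set of homogeneous elements of $\cD^G$ such that every nonzero subsuperspace of $A$ stable under them contains $J$.
\end{Lemma}

\begin{proof}
1) Choose $\theta_1,\dots,\theta_N$ among the homogeneous invariant operators of positive degree so that they generate the same right ideal of $\cD$ as all such operators do.

Take a homogeneous $\phi:I\to\C[V]_k$ with $\phi(1)\ne0$. It is an embedding because the socle of $I$ is $\C\cdot 1$, and it splits because $I$ is injective. Thus any morphism $\psi:I\to\C[V]_d$ equals $\theta\phi$ for some $\theta\in\cD^G$ of degree $d-k$. If $d>k$, then $\theta\in\sum\theta_i\cD$, and so $\psi(I)\subset\sum\theta_i\C[V]$. Apply (i) to the surjection $(f_i)\mapsto\sum\theta_if_i$ onto the last module. We get $\psi(1)\in\sum\theta_iJ$.

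2) Let $f\in A_d$ be nonzero and homogeneous. The map $f\mapsto1$ extends to a morphism $\C[V]_d\to I$. Hence $f$ can be sent to any element of $J_k$ by an invariant operator of degree $k-d$.

Choose homogeneous invariant $\eta_1,\dots,\eta_M$ of negative degree that generate the same left ideal as all invariant operators of negative degree. By the previous paragraph, if $d>k$, then some $\eta_jf$ is nonzero. Now take the $\theta_i$, the $\eta_j$, the Euler operator, and operators that give bases of $\Hom_G(\C[V]_d,\C[V]_k)$ for $d\le k$. A nonzero subsuperspace of $A$ stable under these is graded and contains a nonzero element of degree at most $k$. It therefore contains $J_k$, and by 1) all of $J$.
\end{proof}

\ssec{2.3}
The next lemma is the general form of the theorem of Berezin and Kac.

\begin{Lemma}
If $R\in J$ is even, then $A[R^{-1}]$ is finitely generated, and $\Spec\C[V][R^{-1}]\to\Spec A[R^{-1}]$ is surjective.
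\end{Lemma}

\begin{proof}
Put $\cO=\C[V][R^{-1}]$. Then $\cO^G=A[R^{-1}]$ and $1\in J(\cO)$. By (iii), taking invariants is exact on equivariant $\cO$-modules. The $\cO$-module $N=\cO\otimes\C[G/G_0]$ is Noetherian, so $\cO N^G$ is generated by finitely many invariants. By exactness they generate $N^G$ over $\cO^G$. By Frobenius reciprocity $N^G=\cO^{G_0}$, and this algebra is finitely generated since $G_0$ is reductive.

Now argue as Artin and Tate do. Express the algebra generators of $\cO^{G_0}$, and the products of its $\cO^G$-module generators, through these module generators. The coefficients generate a Noetherian subsuperalgebra of $\cO^G$ over which $\cO^{G_0}$, and hence $\cO^G$, is finite. So $\cO^G$ is finitely generated. Finally, both maps $\Spec\cO\to\Spec\cO^{G_0}\to\Spec\cO^G$ are surjective, the first by reductivity and the second by finiteness.
\end{proof}

\ssec{2.4}
Call $v\in V_{\bar0}$ \emph{typical} if $G_0v$ is closed and no nonzero homological element kills $v$.

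Let $Y\subset V_{\bar0}$ be closed and $G_0$-stable, possibly empty. Then $Y$ is the zero set of a $G$-stable ideal $\mathfrak b\subset\C[V]$. Indeed, let $\mathfrak a$ be the ideal of all functions that vanish on $Y$, and let $q=\dim\g_{\bar1}$. By the Poincar\'e--Birkhoff--Witt theorem $U(\g)\mathfrak a^{q+1}\subset\mathfrak a$, and we take the ideal generated by the left-hand side.

\begin{Lemma}
$1)$ If $v\notin Y$ is typical, there is $R\in J$ with $R(v)=1$ and $R|_Y=0$.

$2)$ Suppose an even $f\in A$ vanishes at all the common zeros of $J$ in $Y$. Then $(f^N-R)|_Y=0$ for some $N>0$ and $R\in J$.
\end{Lemma}

\begin{proof}
1) The stabilizer $K$ of $v$ is quasireductive by Matsushima's theorem, hence linearly reductive by 1.3(a). So the induced module $\C[G/K]$ is injective. The orbit map $G/K\to V$ is a closed embedding of the underlying varieties and is injective on tangent superspaces. It is therefore a closed embedding. Since the orbit misses $Y$, the restriction $\mathfrak b\to\C[G/K]$ is onto. By (ii) and (i), the function $1$ lifts to an element $R\in J(\mathfrak b)$.

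2) Put $\cO=(\C[V]/\mathfrak b)[f^{-1}]$. Some even $R_1,\dots,R_s\in J$ generate the unit ideal of $\cO$. Hence the finite \v Cech complex
$$0\to\cO\to\bigoplus_i\cO[R_i^{-1}]\to\bigoplus_{i<j}\cO[(R_iR_j)^{-1}]\to\cdots\to0$$
is exact. By (iii), all the terms after $\cO$ are injective, hence projective. So the complex splits, $\cO$ is injective, and $1\in J(\cO)$. The module $\cO$ is the direct limit of copies of $\C[V]/\mathfrak b$ under multiplication by $f$, and $I$ is finite-dimensional. Thus $f^N\in J(\C[V]/\mathfrak b)$ for large $N$. It remains to apply (i).
\end{proof}

\section*{\S3. Lowering the rank}

From now on $G=G(E)$ is classical.

\ssec{3.1}
Let $H$ be the space $\C^{2|2}$ in the series $OSp$ and $\C^{1|1}$ in the other series, with the structure of that series. Let $\rho$ be the greatest number of copies of $H$ that split off from $E$. In the order of 1.4,
$$\rho=\min(m,n),\quad n,\quad\min(\lfloor m/2\rfloor,n),\quad n.$$
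If $\rho=0$, then $G$ is linearly reductive and $J(M)=M^G$ for all $M$.

If $\rho>0$, fix a decomposition $E=E'\oplus H$ and put $G'=G(E')$. Fix also a nonzero homological element $x$ of the Lie superalgebra of $G(H)$. It commutes with $G'$. The space $H_x$ is smaller than $H$, has superdimension zero and carries a structure of the same series. Hence $H_x=0$.

\begin{Lemma}
Let $y\ne0$ be homological. After conjugating $y$ by $G_0$, there is a decomposition $E=E_1\oplus E_2$ that respects $y$ and the structure, with
$$yE_1=0,\qquad (E_2)_y=0,\qquad E_1\subset E',\qquad E_2\supset H.$$
\end{Lemma}

\begin{proof}
Let $E_1$ be a complement to $\Ker y\cap yE$ in $\Ker y$, and let $E_2$ be a complement to $E_1$ in $E$ that contains $yE$. For $GQ$ both can be chosen $\sigma$-stable. If $E$ has a form, then $\Ker y=(yE)^\perp$, so $E_1$ is nondegenerate and we take $E_2=E_1^\perp$. The first two conditions hold. The space $E_2$ is nonzero of superdimension zero, so it is a nonempty sum of copies of $H$. An element of $G_0$ takes one of these copies to $H$ and the sum of the other summands of $E$ to $E'$.
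\end{proof}

\ssec{3.2}
For a $G$-module $M$ consider the $G'$-module $M'=M_x$. Iterating, we get modules $M^{(r)}$ over supergroups $G^{(r)}$ for $0\le r\le\rho$, with $M^{(0)}=M$.

Write a tensor module as $V=eT(E)$, where $T(E)$ is a sum of spaces $E^{a,b}$ and $\Pi E^{a,b}$, and $e$ is an even invariant idempotent. The summand $T(E')\subset T(E)$ is killed by $x$, and $T(E)_x=T(E')$. So $V'=e'T(E')$ is a tensor module over $G'$, where $e'$ is induced by $e$. The map $v'\mapsto ev'$ is $G'$-equivariant and sends each class to a representative in $\Ker x$. We use it to regard $V'$ as a subspace of $V$:
$$V\supset V'\supset\dots\supset V^{(\rho)}.$$
Put $A^{(r)}=\C[V^{(r)}]^{G^{(r)}}$ and $A'=A^{(1)}$. Since the functor is symmetric monoidal, $\C[V]'=\C[V']$, and the resulting map $A\to A'$, $f\mapsto f'$, is restriction to $V'$. Likewise $\cD'$ is the algebra of differential operators on $V'$, and
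$$(\theta f)'=\theta'f'\quad\text{for }\theta\in\cD^G,\ f\in A.\eqno(3.1)$$

\ssec{3.3}
\begin{Theorem}
If $\rho>0$, then for every tensor module $M$ the sequence
$$0\to J(M)\to M^G\to (M')^{G'}\to0$$
is exact. In particular, $A/J=A'$, and $\cD^G\to(\cD')^{G'}$ is onto.
\end{Theorem}

\begin{proof}
The sequence is natural and additive in $M$, so its exactness passes to direct sums and summands. It is a complex because $I_x=0$. The functor sends permutations, evaluation, coevaluation and the structure maps of $E$ to those of $E'$. Hence the first fundamental theorem for $G'$ gives surjectivity.

It remains to check exactness in the middle for a Schur module $M$. If $M'\ne0$, then $M^G$ and $(M')^{G'}$ have equal dimensions by Lemma 1.5, and the kernel is zero. Suppose $M'=0$. By (ii) it suffices to show that $M$ is projective, and for this that $E'_\lambda=0$ implies projectivity of $E_\lambda$. By Lemma 3.1 we have $(E_\lambda)_y\cong(E_1)_\lambda=0$ for every homological $y\ne0$. For $GL$, $GQ$ and $OSp$, now apply 1.3(b). For $Pe(n)$, the case of $GL$ shows that $E_\lambda$ is projective over $GL(n|n)$, and we restrict.
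\end{proof}

\section*{\S4. The finite basis and the quotient}

Let $V$ be a tensor module over a classical supergroup $G$.

\ssec{4.1}
\begin{Theorem}
$1)$ There are invariant differential operators $\theta_1,\dots,\theta_N$ of positive degree such that
$$A=\C\oplus(\theta_1A+\dots+\theta_NA).$$
Hence the polynomials $\theta_{i_1}\cdots\theta_{i_k}(1)$, $k\ge0$, span $A$.

$2)$ There is a finitely generated subalgebra $\Theta\subset\cD^G$ whose only stable subsuperspaces in $A$ are $A$ and the kernels of the restrictions $A\to A^{(r)}$, $0\le r\le\rho$. In particular, $A$ is a $\Theta$-module of length at most $\rho+1$.
\end{Theorem}

\begin{proof}
We use induction on $\rho$. For $\rho=0$ we have $J=A$, and the theorem is Lemma 2.2. Let $\rho>0$. By Theorem 3.3, the operators found for $V'$ lift to invariant operators on $V$ of the same degrees. If $J=0$, the lifts suffice, so let $J\ne0$.

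1) For $f\in A_d$, $d>0$, write $f'=\sum\theta_i'f_i'$ and lift the $f_i'$, keeping their degrees. By (3.1), $f-\sum\theta_if_i\in J_d$. So it is enough to add the operators of Lemma 2.2, 1), and the multiplications by a basis of $J_k$. Here $k>0$, because $1'\ne0$.

2) Take the lifted generators together with the operators of Lemma 2.2, 2). A nonzero stable subsuperspace contains $J$, and its image in $A'$ is described by the inductive hypothesis. Conversely, the kernels are stable by (3.1).
\end{proof}

\ssec{4.2}
We allow two \emph{moves} of a point $v\in V_{\bar0}$:

(M1) replace $v$ by any point in the closure of $G_0v$;

(M2) replace $v$ by $v+yw$, where $y$ is homological, $w\in V_{\bar1}$ and $yv=y^2w=0$.

\begin{Lemma}
The moves do not change the image of $v$ under any $G$-invariant morphism $\varphi:V\to X$ to a superscheme over $\C$.
\end{Lemma}

\begin{proof}
A $\C$-point of $X$ is closed, which settles (M1). In (M2) the vector field of $y$ vanishes at every point of the line $v+tyw$. Let $F$ be the pullback of a local function on $X$. Differentiate the identity $yF=0$ along $w$ and evaluate at a point of the line. We find that the derivative of $F$ along $yw$ is zero there. So $\varphi$ is constant on the line.
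\end{proof}

\begin{Theorem}
Every $v\in V_{\bar0}$ can be moved to a point $u$ of some $V^{(r)}$ that is typical for $G^{(r)}$. Two points of $V_{\bar0}$ give the same value to every invariant if and only if they lead to the same $r$ and the same orbit $G^{(r)}_0u$.

In particular, all invariants of positive degree vanish at $v$ if and only if $v$ can be moved to $0$.
\end{Theorem}

\begin{proof}
By (M1) we may assume that $G_0v$ is closed. If $v$ is not typical, it is killed by a homological $y\ne0$, so $\rho>0$. Conjugate $v$ and $y$ as in Lemma 3.1. In the notation of 3.2, $T(E)_y=T(E_1)$, so $v=v_1+yw$ with $v_1\in T(E_1)$ and $y^2w=0$. Applying $e$ gives $v=ev_1+y(ew)$, and thus (M2) takes $v$ to $ev_1$. Since $T(E_1)\subset T(E')$, the new point is killed by $x$. One more move (M2), now with $x$, takes it into $V'$. Moves in $V'$ are moves in $V$, so induction on $\rho$ proves the first assertion.

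By the Lemma, moves preserve the values of invariants. Let $u\in V^{(r)}$ and $\tilde u\in V^{(s)}$ be typical, with $r\le s$, and suppose that $A$ does not separate them. The restriction $A\to A^{(r)}$ is onto, so $A^{(r)}$ does not separate them either. The transfer ideal of $A^{(r)}$ does not vanish at $u$, by Lemma 2.4. If $s>r$, it vanishes at $\tilde u$, by Theorem 3.3. Hence $s=r$. Lemma 2.4 with $Y=G_0^{(r)}\tilde u$ now shows that the orbits coincide.

The last assertion follows because $0$ is typical in $V^{(\rho)}$.
\end{proof}

\ssec{4.3}
Call two points \emph{equivalent} if they can be moved to one point. By Theorem 4.2 this means that $A$ does not separate them.

\begin{Theorem}
$1)$ The morphism $\pi:V\to\Spec A$ is surjective. Every homomorphism $A\to\C$ is evaluation at a point of $V_{\bar0}$.

$2)$ $\Spec A$ is a disjoint union of locally closed subsuperschemes $X_0,\dots,X_\rho$ of finite type. The closed points of $X_r$ are the typical orbits in $V^{(r)}$.

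$3)$ A subset of $V_{\bar0}$ is the zero set of a family of invariants if and only if it is closed and is a union of equivalence classes.

$4)$ Every $G$-invariant morphism from $V$ to a superscheme over $\C$ factors uniquely through $\pi$.
\end{Theorem}

\begin{proof}
1) A prime ideal that does not contain $J$ is in the image by Lemma 2.3. One that contains $J$ is a prime of $A'$, and we use induction on $\rho$. The fiber over the kernel of a homomorphism $A\to\C$ is closed and nonempty, so it contains a closed point.

2) Let $X_r$ be the complement in $\Spec A^{(r)}$ of the zero set of the transfer ideal. By 1) for $V^{(r)}$, it is the image of a Noetherian space. So it is covered by finitely many of the affine superschemes of Lemma 2.3. Its closed points are described by 1) and the proof of Theorem 4.2.

3) Necessity is clear. Let $Y$ be a closed union of classes and let $v\notin Y$. We seek an invariant that vanishes on $Y$ but not at $v$. We may assume that $v$ is typical or lies in $V'$. In the first case use Lemma 2.4, 1).

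In the second case, induction and Theorem 3.3 give an even $f\in A$ that vanishes on $Y\cap V'$ but not at $v$. A common zero of $J$ in $Y$ cannot be equivalent to a typical point of $V$. It is thus equivalent to a point of $Y\cap V'$, and $f$ vanishes at it. Take $f^N-R$ as in Lemma 2.4, 2). This invariant vanishes on $Y$, and its value at $v$ is $f(v)^N\neq0$.

4) Let $\varphi:V\to X$ be invariant and $U\subset X$ affine open. By Lemma 4.2 and 3), $\varphi^{-1}(U)$ is a union of principal open sets $\{f\ne0\}$ with even $f\in A$. On each of them $\varphi$ factors through $\Spec A[f^{-1}]$, because $\C[V][f^{-1}]^G=A[f^{-1}]$. By 1), these spectra cover $\Spec A$ as $U$ varies. A factorization over an open subset of $\Spec A$ is unique, since $\pi$ is surjective on points and injective on local functions. Hence the local factorizations glue.
\end{proof}

\section*{\S5. Poincar\'e series}

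\ssec{5.1}
The following lemma reduces the counting of invariants to Schur modules. Let $\mathcal K$ be the Grothendieck group of tensor modules with respect to direct sums.

\begin{Lemma}
For $G\ne GQ(n)$, the Schur modules and their parity shifts generate $\mathcal K$. For $GQ(n)$, they span $\mathcal K\otimes\mathbb Q$ modulo the relations $[\Pi M]=[M]$.
\end{Lemma}

\begin{proof}
The \emph{level} of an indecomposable tensor module $M$ is the least $a+b$ such that $M$ or $\Pi M$ is a summand of $E^{a,b}$. We use induction on the level, taking $b=0$ for $OSp$ and $Pe$.

By the first fundamental theorem, $\End_GE^{a,b}=\mathcal S+\mathcal N$. Here $\mathcal S$ is the semisimple superalgebra generated by the permutations of like factors and, for $GQ$, by the action of $\sigma$ on each factor. The ideal $\mathcal N$ is spanned by the morphisms that factor through spaces with fewer factors. Up to parity, $M$ is a summand of $F=\epsilon E^{a,b}$ for a primitive even idempotent $\epsilon\in\mathcal S$. Either $F$ is a Schur module up to parity, or $G=GQ(n)$ and $F\oplus\Pi F$ is one.

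The even endomorphisms of $F$ are scalars modulo $\mathcal N$. So in a decomposition of $F$ into indecomposables, all projections but at most one lie in $\mathcal N$. The corresponding summands have level less than $a+b$. Thus $F$ is, up to parity, the sum of $M$ and modules of lower level.
\end{proof}

\ssec{5.2}
Let $\CT$ denote the constant term of a Laurent expansion. For variables $u_1,\dots,u_m,w_1,\dots,w_n$ put
$$\Delta_{m|n}=\frac{\prod_{i\ne j}(1-u_i/u_j)\prod_{i\ne j}(1-w_i/w_j)}{\prod_{i,j}(1+u_i/w_j)(1+w_j/u_i)},$$
expanded in the region where all $|w_j|<|u_i|$.

\begin{Theorem}
For every tensor module $M$ over $G=GL(m|n)$,
$$\dim M^G=\sum_{r=0}^{\min(m,n)}\frac{\CT\big(\ch M^{(r)}\cdot\Delta_{m-r|n-r}\big)}{(m-r)!\,(n-r)!}.$$
\end{Theorem}

\begin{proof}
By Theorem 3.3 it suffices to identify the term $r=0$ with $\dim J(M)$. For $mn=0$ this is Weyl's formula. Let $mn>0$. By Lemma 5.1 we may take $M=E_\lambda\otimes E_\mu^*\neq0$. Then $\dim J(M)$ is $1$ if $\lambda=\mu$ and $\lambda_m\ge n$, and is $0$ otherwise.

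Let $C(u,w)=\prod_{i<j}(u_i-u_j)\prod_{i<j}(w_i-w_j)/\prod_{i,j}(u_i+w_j)$. The formula of Moens and Van der Jeugt \cite{MV} reads
$$C_\lambda(u,w):=C(u,w)s_\lambda(u/w)=\pm\det\begin{pmatrix}(u_i+w_j)^{-1}&u_i^{\lambda_k+m-n-k}\\ w_j^{\lambda'_l+n-m-l}&0\end{pmatrix}.$$
Here $\lambda'$ is the conjugate partition, and $k,l$ run over the positive integers for which the exponents are nonnegative. We need the constant term of $C_\lambda(u,w)C_\mu(u^{-1},w^{-1})$.

In our region, all exponents of the $w_j$ in the first factor are nonnegative, and all exponents of the $u_i$ in the second are nonpositive. If $\lambda_m<n$, the upper right block has fewer than $m$ columns. Then each term of the first determinant contains some $(u_i+w_j)^{-1}$, which has only negative powers of $u_i$, so the constant term is zero. If $\mu_m<n$, each term of the second determinant contains some $(u_i^{-1}+w_j^{-1})^{-1}$, which has only positive powers of $w_j$, and again we get zero. In the remaining case each determinant is a product of an alternant in $u$ and an alternant in $w$, and the constant term is $m!\,n!\,\delta_{\lambda\mu}$.
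\end{proof}

\ssec{5.3}
Let $M$ be a tensor module over $GQ(n)$. For $0\le k\le n$ we have the $GQ(k)$-module $M^{(n-k)}$. Put
$$\kappa_k(M)=\frac1{2^kk!}\CT\Big(\ch M^{(n-k)}\prod_{\substack{1\le i,j\le k\\ i\ne j}}\frac{u_i-u_j}{u_i+u_j}\Big),$$
with the expansion taken for $|u_1|>\dots>|u_k|$.

\begin{Theorem}
The number $\dim M^{GQ(n)}$ is the coefficient of $s^n$ in
$$\frac1{(1-s)\sqrt{1+s}}\sum_{k=0}^n\kappa_k(M)(\arcsin s)^k.$$
\end{Theorem}

\begin{proof}
We recall some facts on the functions $Q_\lambda=2^{\ell(\lambda)}P_\lambda$, see \cite[III.8]{Ma} and \cite{Ji}. Let $Q(z)=\sum_{r\ge0}Q_{(r)}z^r$ and $D(u)=\prod_{i<j}(u_i-u_j)/(u_i+u_j)$. Define $Q_a$ for all $a\in\Z^k$ by
$$D(u)Q(u_1)\cdots Q(u_k)=\sum_aQ_au^a.$$
For strict partitions this is the usual $Q_a$. A last entry $0$ may be deleted, a negative last entry makes $Q_a$ zero, and
$$Q_{(\alpha,p,q,\beta)}+Q_{(\alpha,q,p,\beta)}=2(-1)^p\delta_{p+q,0}\,Q_{(\alpha,\beta)}\eqno(5.1)$$
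for any sequences $\alpha,\beta$. With the scalar product $\langle P_\lambda,Q_\nu\rangle=\delta_{\lambda\nu}$, Cauchy's identity gives $f(u)D(u)=\sum_a\langle f,Q_a\rangle u^a$ for $f$ in the span of the $P_\lambda$.

By Lemma 5.1 we may take $M=E_\lambda\otimes E_\mu^*$. Its character in every rank is $f(u)g(u^{-1})$, where $f=2^{\lceil\ell(\lambda)/2\rceil}P_\lambda$ and $g=2^{\lceil\ell(\mu)/2\rceil}P_\mu$. This defines $\kappa_k$ for all $k$. The product over $i\ne j$ is $(-1)^{\binom k2}D(u)^2$. The substitution $(u_1,\dots,u_k)\mapsto(u_k^{-1},\dots,u_1^{-1})$ preserves both $D$ and the region of expansion. Therefore
$$2^kk!\,\kappa_k=\langle f\otimes g,K_k\rangle,\qquad K_k=(-1)^{\binom k2}\sum_{a\in\Z^k}Q_a\otimes Q_{\bar a},$$
where $\bar a$ is $a$ read backwards.

We compute $K_k$. For $r\ge0$ let $B_r$ be the subsequence of $a$ formed by the entries $\pm r$, and let $k_r$ be its length. Using (5.1), sort $a$ and $\bar a$ by decreasing absolute value, keeping the order inside each subsequence. Two entries with different absolute values are out of order in exactly one of $a$ and $\bar a$. So the total sign, including $(-1)^{\binom k2}$, is $\prod_r(-1)^{\binom{k_r}2}$. The zeros are now at the end and can be deleted.

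For $r>0$, the term vanishes unless $B_r$ is empty, or alternates in sign and both begins and ends with $r$. If $B_r=(r,-r,\dots,r)$ has length $2j+1$, then (5.1) replaces it by $(2(-1)^r)^j$ times the single entry $r$ in each tensor factor. With its sign it thus contributes $(-4)^j$. The number of sequences $a$ with given subsequences is $k!/\prod k_r!$. Since
$$\sum_j(-1)^{\binom j2}\frac{(z/2)^j}{j!}=\sqrt{1+\sin z},\qquad\sum_j(-4)^j\frac{(z/2)^{2j+1}}{(2j+1)!}=\frac{\sin z}2,$$
we obtain
$$\sum_kK_k\frac{z^k}{2^kk!}=\sqrt{1+\sin z}\sum_{\nu\text{ strict}}(\sin z)^{\ell(\nu)}Q_\nu\otimes P_\nu.$$

Pair this with $f\otimes g$, and put $s=\sin z$ and $\ell=\ell(\lambda)$. Modulo $s^{n+1}$, the series in the theorem equals $\delta_{\lambda\mu}2^{2\lceil\ell/2\rceil-\ell}s^\ell/(1-s)$. By Lemma 1.5, its coefficient of $s^n$ is $\dim M^{GQ(n)}$.
\end{proof}

\ssec{5.4}
\begin{Theorem}
For every tensor module $V$ over a classical supergroup, $\sum_d\dim A_d\,t^d$ is a rational function whose poles are roots of unity.
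\end{Theorem}

\begin{proof}
A \emph{Presburger set} is a subset of $\Z^N$ defined by integer linear inequalities, congruences, Boolean operations and quantifiers. Suppose one coordinate $d$ is nonnegative on such a set and takes each value finitely often. Then the sum of $t^d$ over the set is rational, with poles at roots of unity \cite{Wo}. We express our series as a finite linear combination of such sums.

For $GL$ and $GQ$, apply Theorems 5.2 and 5.3 to $\C[V]_d$. The character of $\C[V^{(r)}]_d$ is a sum over the monomials of degree $d$ in a fixed weight basis. The density is a Laurent polynomial times a product of geometric series in the $-w_j/u_i$, resp. in the $-u_j/u_i$ with $i<j$. So the constant term counts the solutions of a linear system in the exponents, with signs that depend on their parities. The exponent vectors of these ratios lie in an open half-space, so there are finitely many solutions for each $d$.

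For $OSp$ and $Pe$, Lemma 5.1 gives $V^*\oplus F_2(E)\cong F_1(E)$, where $F_1,F_2$ are finite sums of Schur functors and their parity shifts. Put $\Psi_{ab}=S^aF_1\otimes\Lambda^bF_2$. By Pieri's rule, $\sum[S^aF]t^a$ and $\sum[\Lambda^bF](-t)^b$ are inverse series over the ring $\mathcal K$. Hence
$$\dim A_d=\sum_{a+b=d}(-1)^b\dim\Psi_{ab}(E)^G=\sum_{a+b=d}(-1)^b\sum_{\lambda\in\Sigma}\langle\psi_{ab},s_\lambda\rangle.$$
Here $\psi_{ab}$ is the symmetric function that records the Schur functors in $\Psi_{ab}$ regardless of parity, and the scalar product is Hall's. The set $\Sigma$ consists of the partitions listed in Lemma 1.5 for which $E_\lambda\ne0$.

A partition in $\Sigma$ has at most $\dim E$ diagonal boxes. Fix their number $k$, and write $\lambda=(p_1,\dots,p_k|q_1,\dots,q_k)$. The relation ``the box $(i,j)$ lies in $\lambda$'' is a Presburger condition on $i,j,p,q$. Hence $\lambda\in\Sigma$ is a Presburger condition on $p,q$. By Giambelli's formula \cite[I.3, Example 9]{Ma},
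$$s_\lambda=\det\Big(\sum_{l=0}^{q_j}(-1)^lh_{p_i+1+l}\,e_{q_j-l}\Big)_{1\le i,j\le k}.$$
Finally, $\langle\psi_{ab},h_{\alpha_1}\cdots h_{\alpha_k}e_{\beta_1}\cdots e_{\beta_k}\rangle$ is the dimension of the weight space $(\alpha|\beta)$ in $\Psi_{ab}(\C^{k|k})$. It counts the monomials of bidegree $(a,b)$ and of that weight in fixed weight bases of $F_1(\C^{k|k})$ and $F_2(\C^{k|k})$. Expanding the determinant, we again get a signed count of points of Presburger sets. It is finite for each $d$, because $|\lambda|$ is bounded in terms of $d$.
\end{proof}

\section*{\S6. Examples}

\ssec{6.1}
On the space $Q(1)$ of queer matrices $a+\alpha$ we have $A=\C\oplus\alpha\C[a]$ \cite[2.1]{Sh}. In Theorem 4.1, 1) one can take $\theta_1=\alpha$ and $\theta_2=a^2\partial_a+2a\alpha\partial_\alpha$, since $\theta_2^k\theta_1(1)=(k+1)!\,\alpha a^k$.

\ssec{6.2}
Let $V=Q(n)^l$ be the space of $l$-tuples of queer matrices. Then $V'=Q(n-1)^l$, and Theorem 5.3 applies degree by degree to the graded characters
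$$\prod_{i,j=1}^k\Big(\frac{1+tu_i/u_j}{1-tu_i/u_j}\Big)^l.$$
For $n=2$ the Poincar\'e series is $\frac78\kappa_0+\frac12\kappa_1+\kappa_2$, and $\kappa_2$ is a sum of two residues, at $u_2/u_1=0$ and $u_2/u_1=t$. For one matrix we get
$$1+\frac t{1-t}+\frac{t^3}{(1-t)(1-t^2)},$$
in agreement with the basis $1,\tau_i,\tau_i\tau_j$ $(i<j)$ of \cite[4.4]{Sh}. For two matrices we get
$$1+\frac{2t(1-2t+2t^2+t^4)}{(1-t)^4(1-t^2)}=1+2t+4t^2+10t^3+20t^4+42t^5+80t^6+\cdots.$$

\ssec{6.3}
Let $V$ be the space of $l$-tuples of even supermatrices of format $m|n$. A closed point of $V$ is a pair of representations $X,Y$, of dimensions $m,n$, of the free algebra on $l$ generators. Its orbit is closed when both are semisimple. The stabilizer is then $\prod GL(m_i|n_i)$, where $m_i,n_i$ are the multiplicities of the simple constituents. So the point is typical exactly when, in addition, $X$ and $Y$ have no common constituent. The closed points of the quotient are thus the virtual representations $[X]-[Y]$.

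By contrast, each closed point of $Q(n)^l$, $n>0$, is fixed by the scalar subgroup $GQ(1)$, so none is typical. The quotient has a single point. This is why the invariants found in \cite{Sh} cannot even detect invertibility.

\ssec{6.4}
Let $G=OSp(m|2n)$ and $h=(h_0,h_1,\dots)$ with $h_j\in(S^jE)_{\bar0}$. Given a finite graph $\Gamma$, with loops and multiple edges allowed, place $h_j$ at each vertex of degree $j$ and contract along the edges. The result $p_\Gamma(h)$ is the mixed partition function of \cite{RS}. Theorem 4.3 gives the algebraic characterization conjectured there, with the dimension $m|2n$ prescribed; compare \cite{Wh}.

\begin{Corollary}
Let $f$ be a function on graphs that is multiplicative on disjoint unions, with $f(\emptyset)=1$. There is an $h$ with $f(\Gamma)=p_\Gamma(h)$ for all $\Gamma$ if and only if the numbers $f(\Gamma)$ satisfy every linear relation among the polynomials $p_\Gamma$.
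\end{Corollary}

\begin{proof}
Necessity is clear. For $V=\bigoplus_{j\le N}S^jE$, the algebra $A$ is spanned by the contractions along graphs with degrees at most $N$. So $f$ defines a homomorphism $A\to\C$. By Theorem 4.3, any finite set of the equations $p_\Gamma=f(\Gamma)$ is solvable. Hence these equations generate a proper ideal of a polynomial ring in countably many variables. Such an ideal has a zero, since $\C$ is uncountable.
\end{proof}

\section*{\S7. Conclusion}

The invariants of a tensor module are built from at most $\rho+1$ transfer ideals, one for each rank. Each of these is controlled by a Noetherian ring, that of differential operators, and each contributes a piece of finite type to the quotient. This is why Hilbert's theorems survive although $A$ itself need not be Noetherian.

The restriction to tensor modules enters through the first fundamental theorem. For other modules we claim only the results of \S2. The quotient of Theorem 4.3 is a coarse one, and we have classified its $\C$-points, not its $\Lambda$-points. Two problems remain even for tensor modules: to bound the degrees of the operators in Theorem 4.1, and to write formulas for $OSp$ and $Pe$ as explicit as those of Theorems 5.2 and 5.3.

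\end{document}
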